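\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\excr}{\ex_r(n,\mathcal{C})}

\title{A logarithmic bound for hypergraphs with no tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that an $r$-uniform hypergraph on $n$ vertices with no tight cycle has $O(n^{r-1}\log n)$ edges. This improves Letzter's bound of $O(n^{r-1}(\log n)^5)$, and by a construction of B.~Janzer it is best possible up to a factor of $O(\log\log n)$. The cycle that we find has length $O(\log n)$.
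\end{abstract}

\section{Introduction}\label{sec:intro}

Every graph with $n$ vertices and $n$ edges contains a cycle, and trees show that this is sharp. The corresponding problem for $r$-uniform hypergraphs (\emph{$r$-graphs}, for short) depends on the kind of cycle that is forbidden. It is easy for Berge cycles, and for loose cycles it is settled, for large $n$, by a theorem of Frankl and F\"uredi \cite{FF}. Here we study tight cycles, which have proved much harder.

A \emph{tight cycle} of length $\ell>r$ consists of $\ell$ distinct, cyclically ordered vertices, any $r$ consecutive ones of which form an edge. We write $\excr$ for the largest number of edges in an $n$-vertex $r$-graph with no tight cycle of any length.

The $r$-sets through a fixed vertex show that $\excr\ge\binom{n-1}{r-1}$. S\'os and Verstra\"ete asked whether equality holds (see \cite{MPS,V}). For $r\ge3$, Huang and Ma \cite{HM} beat this example by a constant factor, and B.~Janzer \cite{J} then proved that $\excr=\Omega(n^{r-1}\log n/\log\log n)$.

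In the other direction, Sudakov and Tomon \cite{ST} found the correct power of $n$, by showing that $\excr\le n^{r-1}e^{O(\sqrt{\log n})}$. Letzter \cite{L} refined their method to obtain $\excr=O(n^{r-1}(\log n)^5)$. As far as we know, this is the best published upper bound; see the recent account of Fang \cite{F}. We reduce the error term to a single logarithm, in every uniformity.

\begin{thm}\label{thm:main}
For every $r\ge3$ there is a constant $K$ such that every $r$-graph with $n\ge2$ vertices and at least $Kn^{r-1}\log n$ edges contains a tight cycle of length at most $K\log n$.
\end{thm}

Thus $\excr=O(n^{r-1}\log n)$, which is within a factor of $O(\log\log n)$ of Janzer's lower bound. We do not close this last gap.

A closely related problem, due to Keevash, Mubayi, Sudakov and Verstra\"ete \cite{KMSV}, asks what average degree forces a rainbow cycle in a properly edge-coloured graph on $n$ vertices. Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ} proved that $O(\log n\log\log n)$ suffices, and Lin \cite{Lin} recently gave a short proof of this. Whether $O(\log n)$ suffices is a well-known open question. Our proof uses ideas from both papers, and its main point is that for tight cycles their $\log\log n$ loss can be avoided.

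Section~\ref{sec:overview} outlines the argument. In Section~\ref{sec:expansion} we introduce the expanders that we need and show that they exist. In Section~\ref{sec:cycles} we find tight cycles in them and deduce Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} discusses what remains open. Logarithms are to base $2$, and $x\lesssim y$ means that $x\le Ky$ for a constant $K$ depending only on $r$.

\section{Overview of the proof}\label{sec:overview}

Call an $(r-1)$-subset of an edge a \emph{face}. As in \cite{ST,L}, we pass to an $r$-partite expander in which all faces have large degree, say at least $d$, and study the faces that can be reached by tight paths from a fixed face $\sigma_0$. As in work on rainbow cycles \cite{T,ABSZ Z}, we split the vertices into two random halves. If most faces can be reached from $\sigma_0$ using the first half, and most faces can reach $\sigma_0$ using the second, then there is a tight cycle.

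We make vertices available gradually, each at a uniformly random time. The number of vertices that are \emph{pivotal} for a face, meaning that their availability decides whether it is reached, is then controlled by the Margulis--Russo formula, as in \cite{Lin}. Suppose that the expander has at most $2^L$ edges. Arguing along the lines of \cite{ABSZZ,Lin}, one expects the reached set to need time about $L/(df)$ to grow from measure $2^{-f-1}$ to measure $2^{-f}$. The sum over $f\le L$ is about $(L\log L)/d$, and this is the source of the unwanted factor. We improve the doubling time to $O((L/f)^{4/5}/d)$, which sums to $O(L/d)$.

The gain comes from two kinds of expansion. The first is a logarithmic Sobolev inequality, which we apply to a function recording how long ago each face was reached. The bound it gives is quadratic in the differences of this function, so short delays cost very little. This use of such inequalities is familiar from the theory of concentration of measure \cite{Led}.

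Long delays are caused by individual pivotal vertices, and to handle them we use expansion inside the links of $(r-2)$-sets. Roughly speaking, the set of faces for which a given vertex $v$ is pivotal has small boundary. So, in a link, it is either much larger than the neighbourhood of $v$, which cannot happen for many $v$, or it is essentially the whole link, which $v$ then does not separate. Here it is crucial that $v$ occurs only once in each link, whereas a colour in the rainbow problem may occur all over the graph. Lemma~\ref{lem:key} makes this precise.

\section{Expansion in weighted hypergraphs}\label{sec:expansion}

Let $G$ be an $r$-partite $r$-graph with parts $V_1,\dots,V_r$, where $r\ge3$ and indices are taken modulo $r$. We identify $G$ with its edge set. For $e\in G$, let $e_i$ be the vertex of $e$ in $V_i$, and call $\partial_ie=e\setminus\{e_i\}$ a \emph{face of type $i$}. The letters $\sigma$ and $\tau$ always denote faces.

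For $i\ne j$, form a bipartite graph on the faces of types $i$ and $j$, in which each $e\in G$ is an edge joining $\partial_ie$ to $\partial_je$. Its components are the \emph{links of type $\{i,j\}$}. We regard a link $R$ as a set of faces, and write $E(R)$ for its edges. All faces of $R$ have the same vertices outside $V_i\cup V_j$. Hence \emph{a face of type $j$ in $R$ is determined by its vertex in $V_i$}.

Given weights $\mu\colon G\to[0,\infty)$, put $\mu(\sigma)=\sum_{e\supset\sigma}\mu(e)$. The weight of a set of edges, or of a set of faces, is the sum of the weights of its members. Fix a positive integer $d$, and for a real vector $x$ define
\[
 \|x\|_*=\max\bigl\{\langle\rho,x\rangle:\ \|\rho\|_\infty\le1,\ \|\rho\|_2\le\sqrt d\bigr\}.
\]
This is a norm, and it is non-decreasing in the absolute value of each entry. It is at most $\|x\|_1$, at most $\sqrt d\,\|x\|_2$, and at least the sum of any $d$ or fewer entries of $x$.

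Let $\pi$ be a probability measure on $G$ that gives every edge positive weight. For a function $h$ on edges and a function $u$ on faces, write
\[
 \|h\|_\sigma=\bigl\|(\pi(e)h(e))_{e\supset\sigma}\bigr\|_*
 \qquad\text{and}\qquad
 \|u\|_R=\bigl\|(\pi(\sigma)u(\sigma))_{\sigma\in R}\bigr\|_*.
\]
For $h\ge0$, let $\Ent(h)=\sum_e\pi(e)h(e)\log(h(e)/\bar h)$, where $\bar h=\sum_e\pi(e)h(e)$. For a subset $A$ of a link $R$, let $\beta(A)$ be the weight of the edges of $R$ with exactly one end in $A$. We call $(G,\pi)$ a \emph{$(d,L)$-expander} if $|G|\le2^L$ and the following hold.
\begin{itemize}
\item[(E1)] $\pi(e)\le\pi(\sigma)/d$ whenever $\sigma\subset e$.
\item[(E2)] For all non-negative functions $g$ on edges and $c$ on faces,
\[
 \Ent(g^2)\le18r^2L\sum_\sigma\bigl\|(g-c(\sigma))^2\bigr\|_\sigma.
\]
\item[(E3)] If $R$ is a link and $A\subseteq R$ has $\pi(A)\le\pi(R)/2$, then $\|\one_A\|_R\le5r\sqrt{\pi(A)\beta(A)}$.
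\end{itemize}

The next lemma provides expanders. In the tradition of \cite{KS,SS,ST}, we obtain them by optimising a trade-off between density and size. Here we optimise over weightings, and add a term that rewards small links.

\begin{lem}\label{lem:existence}
Let $\HH$ be a non-empty $r$-partite $r$-graph with at most $2^L$ edges, in which every face lies in at least $4r^4d$ edges. Then there is a $(d,L)$-expander $(G,\pi)$ with $G\subseteq\HH$.
\end{lem}

\begin{proof}
Put $\eps=1/(2r^2)$ and $\psi(x,y)=dx^2/(y+dx)$ for $x,y\ge0$, with $\psi(0,0)=0$. The function $\psi$ is continuous, convex and non-increasing in $y$, and $\partial\psi/\partial x\le1$. For non-empty $G\subseteq\HH$ and weights $\mu$ on $G$, define
\begin{gather*}
 P(\mu)=\sum_\sigma\bigl\|(\mu(e))_{e\supset\sigma}\bigr\|_*,\qquad
 \eta(\mu)=\sum_e\mu(e)\log\frac{\mu(G)}{\mu(e)},\qquad
 W_G(\mu)=\sum_R\sum_{\sigma\in R}\psi\bigl(\mu(\sigma),\mu(R)\bigr),\\
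 \Phi_G(\mu)=P(\mu)+\frac{\eps}{L}\,\eta(\mu)-\eps W_G(\mu),
\end{gather*}
where $R$ ranges over the links of $G$ of all types. These functions are continuous and homogeneous of degree one, and $P$ and $\eta$ are non-decreasing in each $\mu(e)$. The function $W_G$ is convex. Its partial derivatives are at most $r(r-1)$, since each edge has $r$ faces and each face lies in $r-1$ links.

Choose $G$ and a probability measure $\pi$ on $G$ that minimise $\Phi_G(\pi)$, and let $\lambda$ be the minimum. Deleting edges of weight zero can only split links, which does not decrease $W$, so we may assume that $\pi$ is positive on $G$. The uniform measure on $\HH$ has $P\le\eps r$ (use $\|x\|_*\le\sqrt d\,\|x\|_2$) and $\eta\le L$. Thus $\lambda\le\eps(r+1)$. By homogeneity,
\begin{equation}\label{eq:min}
 \Phi_{G'}(\mu)\ge\lambda\,\mu(G')\qquad\text{for all non-empty $G'\subseteq\HH$ and all weights $\mu$ on $G'$.}
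\end{equation}

\emph{Proof of (E1).} If $x$ has positive entries, the maximiser $\rho$ in the definition of $\|x\|_*$ is unique. Indeed, either $x$ has at most $d$ entries and $\rho$ is the all-ones vector, or every maximiser lies on the sphere $\|\rho\|_2=\sqrt d$. So the norm is differentiable at $x$, with gradient $\rho\ge0$. Let $\rho_\sigma$ be this gradient at $(\pi(e))_{e\supset\sigma}$. By \eqref{eq:min}, all partial derivatives of $\Phi_G$ at $\pi$ equal $\lambda$. Hence, for every $e\in G$,
\[
 \sum_{\sigma\subset e}\rho_\sigma(e)\le\lambda+\eps r(r-1)\le\eps(r^2+1)<1.
\]
The constraint $\|\rho\|_\infty\le1$ is therefore inactive, and so
\begin{equation}\label{eq:rho}
 \rho_\sigma(e)=\frac{\sqrt d\,\pi(e)}{w_\sigma},\qquad\text{where } w_\sigma^2=\sum_{e\supset\sigma}\pi(e)^2.
\end{equation}
As $\sum_{e\supset\sigma}\rho_\sigma(e)\ge\sum_{e\supset\sigma}\rho_\sigma(e)^2=d$, we get $\pi(e)/\pi(\sigma)=\rho_\sigma(e)/\sum_{e'\supset\sigma}\rho_\sigma(e')\le1/d$.

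\emph{Proof of (E2).} Let $h\ge0$. By \eqref{eq:min}, $\Phi_G(h\pi)-\langle\nabla\Phi_G(\pi),h\pi\rangle\ge0$. The contribution of $-\eps W_G$ to the left-hand side is at most zero, by convexity and homogeneity, and that of $\eps\eta/L$ is $-\eps\Ent(h)/L$. Thus
\begin{equation}\label{eq:breg}
 \Ent(h)\le2r^2L\sum_\sigma B_\sigma(h),\qquad\text{where }
 B_\sigma(h)=\|h\|_\sigma-\sum_{e\supset\sigma}\rho_\sigma(e)\pi(e)h(e).
\end{equation}
Fix $\sigma$, put $c=c(\sigma)$, and write $g^2=h_1+h_2$ with $h_1=\min(g,2c)^2$. Since $0\le h_2\le4(g-c)^2$, we have $B_\sigma(h_2)\le4\|(g-c)^2\|_\sigma$. If $c=0$ then $h_1=0$. Otherwise, the AM--GM inequality gives
\[
 \|h_1\|_\sigma\le\sqrt d\,\Bigl(\sum_{e\supset\sigma}\pi(e)^2h_1(e)^2\Bigr)^{1/2}
 \le\frac{\sqrt d}{2c^2w_\sigma}\sum_{e\supset\sigma}\pi(e)^2\bigl(c^4+h_1(e)^2\bigr).
\]
Using \eqref{eq:rho} and $|h_1-c^2|\le3c|g-c|$, we deduce that
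\[
 B_\sigma(h_1)\le\frac1{2c^2}\sum_{e\supset\sigma}\rho_\sigma(e)\pi(e)\bigl(h_1(e)-c^2\bigr)^2\le\frac92\bigl\|(g-c)^2\bigr\|_\sigma.
\]
As $B_\sigma$ is subadditive, $B_\sigma(g^2)\le9\|(g-c)^2\|_\sigma$, and (E2) follows from \eqref{eq:breg}.

\emph{Proof of (E3).} Write $\beta=\beta(A)$. If $\beta\ge\pi(A)/2$, the bound follows from $\|\one_A\|_R\le\pi(A)$, so suppose otherwise. Obtain $G'$ from $G$ by deleting the edges of $R$ with exactly one end in $A$. Let $\mu$ agree with $\pi$ on $G'$ and vanish elsewhere. By \eqref{eq:min} and the monotonicity of $P$ and $\eta$,
\[
 \lambda(1-\beta)\le\Phi_{G'}(\mu)\le\lambda+\eps\bigl(W_G(\pi)-W_{G'}(\mu)\bigr).
\]
Since $\lambda\le\eps(r+1)$ and $W_G(\pi)\le W_G(\mu)+r(r-1)\beta$, this yields
\begin{equation}\label{eq:gain}
 W_{G'}(\mu)-W_G(\mu)\le(r^2+1)\beta.
\end{equation}
On the other hand, $\mu(A)=\pi(A)-\beta\ge\pi(A)/2$ and $\mu(R)=\pi(R)-2\beta\ge2\mu(A)$. For $\sigma\in A$, the edges of $G'$ at $\sigma$ have distinct other ends in $A$, so (E1) gives $d\mu(\sigma)\le\pi(A)$. No term of $W$ decreases when we pass from $G$ to $G'$, and the links of $G'$ that arise from $R$ and meet $A$ lie inside $A$. Therefore
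\[
 W_{G'}(\mu)-W_G(\mu)\ge\sum_{\sigma\in A}\Bigl(\psi\bigl(\mu(\sigma),\mu(A)\bigr)-\psi\bigl(\mu(\sigma),2\mu(A)\bigr)\Bigr)
 \ge\frac{d\sum_{\sigma\in A}\mu(\sigma)^2}{12\pi(A)}.
\]
Together with \eqref{eq:gain}, this shows that
\[
 \|\one_A\|_R\le\beta+\Bigl(d\sum_{\sigma\in A}\mu(\sigma)^2\Bigr)^{1/2}\le5r\sqrt{\pi(A)\beta}.\qedhere
\]
\end{proof}

We shall use (E3) for functions rather than sets. For a non-negative function $u$ on faces, let $m_R(u)$ be its \emph{median} on the link $R$, that is, the least $m$ with $\pi(\{\sigma\in R:u(\sigma)\le m\})\ge\pi(R)/2$. Note that $m_R(u^2)=m_R(u)^2$ and
\begin{equation}\label{eq:median}
 \pi(R)\,m_R(u)\le2\sum_{\sigma\in R}\pi(\sigma)u(\sigma).
\end{equation}

\begin{lem}\label{lem:nash}
Let $R$ be a link of type $\{i,j\}$ in a $(d,L)$-expander, and let $u$ be a non-negative function on faces. Then
\[
 \|u-m_R(u)\|_R\lesssim\Bigl(\sum_{\sigma\in R}\pi(\sigma)u(\sigma)\Bigr)^{1/2}
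 \Bigl(\sum_{e\in E(R)}\pi(e)\,|u(\partial_ie)-u(\partial_je)|\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Put $m=m_R(u)$. Let $A_t=\{\sigma\in R:u(\sigma)>t\}$ for $t\ge m$, and $A_t=\{\sigma\in R:u(\sigma)\le t\}$ for $0\le t<m$. Then $\pi(A_t)\le\pi(R)/2$ and $|u-m|=\int_0^\infty\one_{A_t}\,dt$ on $R$. By (E3) and Cauchy--Schwarz,
\[
 \|u-m\|_R\lesssim\Bigl(\int_0^\infty\pi(A_t)\,dt\Bigr)^{1/2}\Bigl(\int_0^\infty\beta(A_t)\,dt\Bigr)^{1/2}.
\]
The first integral is $\sum_{\sigma\in R}\pi(\sigma)|u(\sigma)-m|$, which is at most $3\sum_{\sigma\in R}\pi(\sigma)u(\sigma)$ by \eqref{eq:median}. The second is the sum over $E(R)$ in the statement.
\end{proof}

\section{Existence of tight cycles in expanders}\label{sec:cycles}

Throughout this section $(G,\pi)$ is a $(d,L)$-expander with vertex set $V$. Give the vertices independent labels $\omega_v$, uniform in $[0,1]$. Put $C_q=\{v\in V:\omega_v\le q\}$ and $J=[1/4,1/2]$. We abbreviate $C\cup\{v\}$ and $C\setminus\{v\}$ to $C+v$ and $C-v$.

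Let $A$ be a $\{0,1\}$-valued function on the subsets of $V$. A vertex $v$ is \emph{pivotal} for $A$ at $C$ if $A(C+v)\ne A(C-v)$. We call $A$ \emph{unimodal} if $A(C')=1$ whenever $C\subseteq C'\subseteq C''$ and $A(C)=A(C'')=1$. Our first lemma is a second-moment version of the Margulis--Russo formula.

\begin{lem}\label{lem:russo}
Let $A$ be unimodal, and let $p$ be the probability that $A(C_q)=1$ for some $q\in J$. Let $s(C)$ be the number of vertices that are pivotal for $A$ at $C$, and put $I=\int_Js(C_q)\,dq$. Then $\E I\le4p$ and $\E I^2\le32p$.
\end{lem}

\begin{proof}
Let $s^+(C)$ count the pivotal vertices outside $C$, and put $I^+(a)=\int_a^{1/2}s^+(C_q)\,dq$. The process $(C_q)$ is Markov, and each vertex outside $C_q$ is added at rate $1/(1-q)\ge1$. So $\E[I^+(a)\mid C_a]$ is at most the conditional expected number of changes of $A(C_q)$ for $q\in(a,1/2]$. There are at most two changes, and there are none unless $A(C_q)=1$ for some $q\in J$. Hence $\E[I^+(a)\mid C_a]\le2$ and $\E I^+(1/4)\le2p$. It follows that
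\[
 \E\bigl[I^+(1/4)^2\bigr]=2\,\E\int_Js^+(C_a)\,I^+(a)\,da\le4\,\E I^+(1/4)\le8p.
\]
When time is reversed, each vertex of $C_q$ is removed at rate $1/q\ge1$, so the same bounds hold for the pivotal vertices inside $C_q$. Combining the two contributions proves the lemma.
\end{proof}

Now suppose that each face $\sigma$ has its own $\{0,1\}$-valued function $A_\sigma$. An edge $e$ is \emph{split} at $C$ if the $r$ values $A_{\partial_ie}(C)$ are not all equal. The family $(A_\sigma)$ is \emph{compatible} if, whenever $e$ is split at $C$, there is an $i$ such that $e_i$ is pivotal for $A_{\partial_ie}$ at $C$. With $|\cdot|$ denoting Lebesgue measure, define the random variables
\begin{align*}
 F(\sigma)&=|\{q\in J:A_\sigma(C_q)=1\}|, &
 D_v(\sigma)&=|\{q\in J:\text{$v$ is pivotal for $A_\sigma$ at $C_q$}\}|,\\
 \Gamma(e)&=|\{q\in J:\text{$e$ is split at $C_q$}\}|, &
 I(\sigma)&=\sum_{v\in V}D_v(\sigma),
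\end{align*}
and let $X,Y\ge0$ be given by
\[
 X^2=\E\sum_\sigma\pi(\sigma)F(\sigma)^2,\qquad
 Y^2=\frac1{d^2}\,\E\sum_\sigma\pi(\sigma)I(\sigma)^2.
\]
Write $F_i(e)=F(\partial_ie)$ and $\Delta_i(e)=D_{e_i}(\partial_ie)$. For a compatible family,
\begin{equation}\label{eq:compat}
 |F_i(e)-F_j(e)|\le\Gamma(e)\le\sum_{k=1}^r\Delta_k(e)\qquad\text{for all $e$, $i$ and $j$.}
\end{equation}

The following lemma is the heart of the proof. Part (a), combined with (E2), would bound the entropy in part (b) by $O(LXY)$. What matters in (b) is that the exponent of $Y$ is larger than $1$.

\begin{lem}\label{lem:key}
Let $(A_\sigma)$ be a compatible family. Then
\begin{itemize}
\item[(a)] $\E\sum_e\pi(e)\Gamma(e)^2\lesssim XY$;
\item[(b)] there is a random function $g$ on $G$, with $g(e)\in\{F_1(e),\dots,F_r(e)\}$ for every $e$, such that
\[
 \E\Ent(g^2)\lesssim L\bigl(X^{3/4}Y^{5/4}+Y^2\bigr).
\]
\end{itemize}
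\end{lem}

\begin{proof}
For a non-negative random variable $Z$ determined by $(C_q)_{q\in J}$, let $Z^{+v}$ and $Z^{-v}$ be its values when each $C_q$ is replaced by $C_q+v$ and by $C_q-v$, respectively. We have $Z=Z^{+v}$ if $\omega_v\le1/4$, and $Z=Z^{-v}$ if $\omega_v>1/2$. None of $Z^{+v}$, $Z^{-v}$ and $D_v(\sigma)$ depends on $\omega_v$. Therefore
\begin{equation}\label{eq:resample}
 \E\bigl[D_v(\sigma)(Z^{+v}+Z^{-v})\bigr]\le4\,\E\bigl[D_v(\sigma)Z\bigr].
\end{equation}
Since $D_v(\sigma)\le F(\sigma)^{+v}+F(\sigma)^{-v}$, this and Cauchy--Schwarz give
\begin{equation}\label{eq:first}
 \frac1d\,\E\sum_v\sum_\sigma\pi(\sigma)D_v(\sigma)^2\le\frac4d\,\E\sum_\sigma\pi(\sigma)I(\sigma)F(\sigma)\le4XY.
\end{equation}
By (E1), the left-hand side is at least $\E\sum_e\pi(e)\sum_i\Delta_i(e)^2$. So (a) follows from \eqref{eq:compat}.

We turn to (b). For each edge $e$, let $k(e)$ be the least index $k$ maximising $\Delta_k(e)$, and put $g(e)=F_{k(e)}(e)$. Given a face $\tau$ of type $j$ and an index $i\ne j$, let $R$ be the link of type $\{i,j\}$ containing $\tau$, let $v$ be the vertex of $\tau$ in $V_i$, and put
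\[
 a_i(\tau)=m_R(D_v),\qquad b_i(\tau)=m_R(F).
\]
We claim that there is a number $c(\tau)\ge0$ such that every edge $e\supset\tau$ satisfies
\begin{equation}\label{eq:pointwise}
\begin{split}
 \bigl(g(e)-c(\tau)\bigr)^2\lesssim{}&\sum_{i\ne j}\Bigl(\bigl(\Delta_i(e)-a_i(\tau)\bigr)^2+a_i(\tau)\,|F_i(e)-b_i(\tau)|\Bigr)\\
 &+\sum_{l\ne l'}\min\bigl(\Delta_l(e),\Delta_{l'}(e)\bigr)^2.
\end{split}
\end{equation}
To see this, choose $i\ne j$ maximising $a_i(\tau)$, and write $a=a_i(\tau)$. Let $c(\tau)$ be the point of the interval $[F(\tau)-ra,F(\tau)+ra]$ nearest to $b_i(\tau)$. Fix $e\supset\tau$, and put $k=k(e)$ and $\delta=\max_{l\ne j}|\Delta_l(e)-a_l(\tau)|$. If $k=j$ then $g(e)=F(\tau)$. Otherwise \eqref{eq:compat} gives $|g(e)-F(\tau)|\le r\Delta_k(e)\le r(a+\delta)$. In both cases $g(e)$ is within $r\delta$ of the interval, so
\[
 |g(e)-c(\tau)|\le r\delta+2ra.
\]
If $k\ne i$, then $a\le\delta+\Delta_i(e)=\delta+\min(\Delta_i(e),\Delta_k(e))$, and \eqref{eq:pointwise} follows. If $k=i$, then $g(e)=F_i(e)$. Projection onto an interval does not increase distances, so in this case
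\[
 |g(e)-c(\tau)|\le r\delta+\min\bigl(2ra,|F_i(e)-b_i(\tau)|\bigr),
\]
and again \eqref{eq:pointwise} follows.

Now apply (E2) and \eqref{eq:pointwise}, using $\|x\|_*\le\|x\|_1$ for the last sum in \eqref{eq:pointwise}. It remains to show, for fixed $i\ne j$, that each of
\[
 S_1=\sum_\tau\bigl\|(\Delta_i-a_i(\tau))^2\bigr\|_\tau,\qquad
 S_2=\sum_\tau a_i(\tau)\,\|F_i-b_i(\tau)\|_\tau,\qquad
 S_3=\sum_e\pi(e)\min\bigl(\Delta_i(e),\Delta_j(e)\bigr)^2
\]
has expectation $\lesssim X^{3/4}Y^{5/4}+Y^2$. Here and below, $\tau$ ranges over the faces of type $j$, and $R$ over the links of type $\{i,j\}$.

We use two facts about a link $R$. First, distinct faces $\tau\in R$ have distinct vertices $v\in V_i$, and $\Delta_i(e)=D_v(\partial_ie)$ for all $e\supset\tau$. Second, the faces $\partial_ie$ with $e\supset\tau$ are distinct members of $R$. So (E1) implies that, for $\tau\in R$ and every function $u$ on faces,
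\begin{equation}\label{eq:local}
 \|u\circ\partial_i\|_\tau\le\frac1d\,\|u\|_R\qquad\text{and}\qquad\pi(\tau)\le\frac{\pi(R)}d.
\end{equation}

\emph{Bounding $S_1$.} As $(x-y)^2\le|x^2-y^2|$ for $x,y\ge0$, we get from \eqref{eq:local} that
\[
 S_1\le\frac1d\sum_R\sum_v\bigl\|D_v^2-m_R(D_v^2)\bigr\|_R.
\]
By Lemma~\ref{lem:nash}, Cauchy--Schwarz and \eqref{eq:first}, it follows that $\E S_1\lesssim(XY)^{1/2}Q^{1/2}$, where
\[
 Q=\frac1d\,\E\sum_v\sum_e\pi(e)\,\bigl|D_v(\partial_ie)^2-D_v(\partial_je)^2\bigr|.
\]
If $v$ is pivotal at $C$ for exactly one of $A_{\partial_ie}$ and $A_{\partial_je}$, then $e$ is split at $C+v$ or at $C-v$. Hence $|D_v(\partial_ie)-D_v(\partial_je)|\le\Gamma(e)^{+v}+\Gamma(e)^{-v}$. Using \eqref{eq:resample}, Cauchy--Schwarz and (a), we obtain
\[
 Q\le\frac4d\,\E\sum_e\pi(e)\bigl(I(\partial_ie)+I(\partial_je)\bigr)\Gamma(e)\lesssim Y(XY)^{1/2}.
\]
Thus $\E S_1\lesssim X^{3/4}Y^{5/4}$.

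\emph{Bounding $S_2$.} By \eqref{eq:local}, $S_2\le\frac1d\sum_R\|F-m_R(F)\|_R\sum_vm_R(D_v)$. By \eqref{eq:median} and Cauchy--Schwarz,
\[
 \sum_vm_R(D_v)\le2\pi(R)^{-1/2}\Bigl(\sum_{\sigma\in R}\pi(\sigma)I(\sigma)^2\Bigr)^{1/2}.
\]
By Lemma~\ref{lem:nash}, \eqref{eq:compat} and Cauchy--Schwarz,
\[
 \|F-m_R(F)\|_R\lesssim\pi(R)^{1/2}\Bigl(\sum_{\sigma\in R}\pi(\sigma)F(\sigma)^2\Bigr)^{1/4}\Bigl(\sum_{e\in E(R)}\pi(e)\Gamma(e)^2\Bigr)^{1/4}.
\]
Multiply these bounds, sum over $R$ and take expectations. H\"older's inequality and (a) give $\E S_2\lesssim Y\cdot X^{1/2}\cdot(XY)^{1/4}=X^{3/4}Y^{5/4}$.

\emph{Bounding $S_3$.} For $e\supset\tau$ we have
\[
 \min\bigl(\Delta_i(e),\Delta_j(e)\bigr)^2\le2\min\bigl(|\Delta_i(e)-a_i(\tau)|,\Delta_j(e)\bigr)^2+2a_i(\tau)\Delta_j(e).
\]
Note that $\sum_{e\supset\tau}\Delta_j(e)\le I(\tau)$. In particular, at most $d$ edges $e\supset\tau$ have $\Delta_j(e)>I(\tau)/d$, and the sum of $\pi(e)(\Delta_i(e)-a_i(\tau))^2$ over these edges is at most $\|(\Delta_i-a_i(\tau))^2\|_\tau$. Using (E1) for the last term, we find that
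\[
 S_3\le2S_1+\frac2{d^2}\sum_\tau\pi(\tau)I(\tau)^2+\frac2d\sum_\tau\pi(\tau)a_i(\tau)I(\tau).
\]
By \eqref{eq:local}, \eqref{eq:median} and \eqref{eq:first},
\[
 \E\sum_\tau\pi(\tau)a_i(\tau)^2\le\frac1d\,\E\sum_R\sum_v\pi(R)\,m_R(D_v^2)\lesssim XY.
\]
So Cauchy--Schwarz gives $\E S_3\lesssim\E S_1+Y^2+X^{1/2}Y^{3/2}\lesssim X^{3/4}Y^{5/4}+Y^2$, as required.
\end{proof}

We now apply Lemma~\ref{lem:key} to reachability. A \emph{forward path} is a sequence of at least $r-1$ distinct vertices in which every vertex of $V_i$ (other than the last vertex) is followed by a vertex of $V_{i+1}$, and every $r$ consecutive vertices form an edge of $G$. It goes \emph{from $\sigma_0$ to $\sigma$} if its first $r-1$ vertices form $\sigma_0$ and its last $r-1$ vertices form $\sigma$. Fix a face $\sigma_0$ of type $1$ with $\pi(\sigma_0)\ge2^{-L}$, which exists since $|G|\le2^L$. For $C\subseteq V$, let $U(C)$ be the set of faces $\sigma$ for which there is a forward path from $\sigma_0$ to $\sigma$ with all its vertices in $C\cup\sigma$. The next lemma shows that a random half of the vertices suffices to reach most faces.

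\begin{lem}\label{lem:reach}
There is a constant $K_0=K_0(r)$ such that the following holds whenever $L\ge1$ and $d\ge K_0L$. Let $B$ be a uniformly random subset of $V\setminus\sigma_0$. Then, with probability at least $3/4$, the faces of type $1$ in $U(B\cup\sigma_0)$ have total weight at least $3/4$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the event that $\sigma_0\subseteq C_{1/4}$; it has probability $4^{-(r-1)}$. Conditioned on $\mathcal A$, the set $C_{1/2}$ has the same distribution as $B\cup\sigma_0$. Define
\[
 \vol(C)=\pi\bigl(\{\sigma\in U(C):\sigma\subseteq C\}\bigr),
\]
which is non-decreasing in $C$. Let $T_f$ be the first $q\in J$ with $\vol(C_q)\ge2^{-f}$, or $1/2$ if there is no such $q$. For $z\in(0,\infty]$, put
\[
 A^z_\sigma(C)=\begin{cases}1&\text{if $\sigma\in U(C)$ and $\vol(C\cup\sigma)<z$,}\\0&\text{otherwise.}\end{cases}
\]
The first condition is increasing in $C$ and the second is decreasing, so $A^z_\sigma$ is unimodal. It depends only on $C\setminus\sigma$.

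Let us check that the family $(A^z_\sigma)$ is compatible. Suppose that, for every $i$, the vertex $e_i$ is not pivotal for $A^z_{\partial_ie}$ at $C$, and that $A^z_{\partial_je}(C)=1$ for some $j$. Since $A^z_{\partial_je}(C+e_j)=1$, we have $\vol(C\cup e)<z$. Since $A^z_{\partial_je}(C-e_j)=1$, some forward path from $\sigma_0$ to $\partial_je$ lies in $C\cup e$ and avoids $e_j$. Appending $e_j$ gives a forward path to $\partial_{j+1}e$ that lies in $C\cup e$. Hence $A^z_{\partial_{j+1}e}(C+e_{j+1})=1$, and so $A^z_{\partial_{j+1}e}(C)=1$. Repeating this argument shows that $e$ is not split at $C$.

\emph{Step 1: doubling the volume.} We show that there is a positive integer $f_0=f_0(r)$ such that
\begin{equation}\label{eq:double}
 \E[T_f-T_{f+1}]\lesssim\frac1d\Bigl(\frac Lf\Bigr)^{4/5}\qquad\text{for all integers $f$ with $f_0\le f\le L$.}
\end{equation}
Use the family $(A^z_\sigma)$ with $z=2^{-f}$. Let $\Sigma$ be the set of faces $\sigma\subseteq C_{1/4}$ such that $A^z_\sigma(C_q)=1$ for some $q\in J$. Each of them is counted in the volume of the largest set $C_q$, $q\in J$, of volume less than $z$. So $\pi(\Sigma)\le z$. The event $\sigma\subseteq C_{1/4}$ has probability $4^{-(r-1)}$ and is independent of the process $(A^z_\sigma(C_q))_{q\in J}$. Consequently, using Lemma~\ref{lem:russo} for the bound on $Y$,
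\begin{equation}\label{eq:XY}
 X^2=4^{r-1}\,\E\sum_{\sigma\in\Sigma}\pi(\sigma)F(\sigma)^2
 \qquad\text{and}\qquad
 Y^2\le\frac{32\cdot4^{r-1}}{d^2}\,\E\,\pi(\Sigma)\lesssim\frac z{d^2}.
\end{equation}

Let $g$ be given by Lemma~\ref{lem:key}, and let $S$ be the set of edges that contain a face of $\Sigma$; then $\pi(S)\le2^{-f}$. By \eqref{eq:compat}, $F(\sigma)\le g(e)+\Gamma(e)$ whenever $\sigma\subset e$. So \eqref{eq:XY} and Lemma~\ref{lem:key}(a) give
\[
 X^2\lesssim\E\sum_{e\in S}\pi(e)g(e)^2+XY.
\]
The function $\phi=(1+2^f\one_S)/2$ has $\pi$-average at most $1$. By the non-negativity of relative entropy,
\[
 \Ent(g^2)\ge\sum_e\pi(e)g(e)^2\log\phi(e)\ge f\sum_{e\in S}\pi(e)g(e)^2-\sum_e\pi(e)g(e)^2.
\]
The last sum has expectation at most $X^2$. Combining these bounds with Lemma~\ref{lem:key}(b), we get
\[
 fX^2\lesssim X^2+fXY+L\bigl(X^{3/4}Y^{5/4}+Y^2\bigr).
\]
If $f_0$ is large enough, the term $X^2$ on the right can be absorbed into the left-hand side. Since $f\le L$, either $X\le Y$ or $fX^2\lesssim LX^{3/4}Y^{5/4}$. In both cases
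\begin{equation}\label{eq:Xsmall}
 X\lesssim(L/f)^{4/5}\,Y.
\end{equation}

Suppose that $T_{f+1}<T_f$. Then the faces counted in $\vol(C_{T_{f+1}})$ have total weight at least $z/2$, and each of them has $A^z_\sigma(C_q)=1$ for all $q\in[T_{f+1},T_f)$. Hence $X^2\ge\frac z2\,\E[(T_f-T_{f+1})^2]$. Together with \eqref{eq:XY} and \eqref{eq:Xsmall}, this proves \eqref{eq:double}.

On the event $\mathcal A$ we have $\vol(C_{1/4})\ge\pi(\sigma_0)\ge2^{-L}$, so $T_f=1/4$ for all $f>L$. As $\sum_{1\le f\le L}f^{-4/5}\le5L^{1/5}$, summing \eqref{eq:double} gives $\E[T_{f_0}-1/4\mid\mathcal A]\lesssim L/d$. By Markov's inequality, if $K_0$ is large then
\begin{equation}\label{eq:constvol}
 \mathbb P\bigl(\vol(C_{3/8})\ge2^{-f_0}\mid\mathcal A\bigr)\ge7/8.
\end{equation}

\emph{Step 2: from constant weight to most faces.} Now use the family with $z=\infty$. By \eqref{eq:compat}, (E1) and Lemma~\ref{lem:russo},
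\[
 \E\sum_e\pi(e)\Gamma(e)\le\frac1d\,\E\sum_\sigma\pi(\sigma)I(\sigma)\le\frac{4r}d.
\]
So, conditioned on $\mathcal A$, with probability at least $7/8$ we have $\sum_e\pi(e)\Gamma(e)\le32r\cdot4^{r-1}/d$. Suppose that this holds and that $\vol(C_{3/8})\ge2^{-f_0}$. By \eqref{eq:constvol}, these events occur together with conditional probability at least $3/4$. By averaging, there is $q\in[3/8,1/2]$ at which the split edges have total weight $\gamma\lesssim1/d$.

Let $S$ now be the set of edges all of whose faces lie in $U(C_q)$. Then $r(\pi(S)+\gamma)\ge\pi(U(C_q))\ge2^{-f_0}$, so $\pi(S)\ge2^{-f_0}/(2r)$ if $K_0$ is large. Apply (E2) with $g=\one_S$ and $c=\one_{U(C_q)}$. For $\sigma\subset e$ we have $g(e)=c(\sigma)$ unless $e$ is split, and therefore
\[
 \pi(S)\log\frac1{\pi(S)}\lesssim L\gamma\lesssim\frac1{K_0}.
\]
For large $K_0$ this forces $\pi(S)\ge3/4$. Since $\partial_1e\in U(C_{1/2})$ for every $e\in S$, the lemma follows.
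\end{proof}

Two applications of Lemma~\ref{lem:reach} produce a cycle. We may assume that $K_0(r)$ is an integer and at least $2r$.

\begin{thm}\label{thm:cycle}
Let $r\ge3$, $L\ge1$ and $d\ge K_0(r)L$. Then every $r$-partite $r$-graph that carries a $(d,L)$-expander contains a tight cycle of length at least $2r$ that visits the parts in cyclic order.
\end{thm}

\begin{proof}
Let $(G,\pi)$ be the expander and choose $\sigma_0$ as above. Split $V\setminus\sigma_0$ uniformly at random into sets $B$ and $B'$. The definition of an expander does not depend on the order of the parts. We may thus apply Lemma~\ref{lem:reach} to $B$, and also to $B'$ with the cyclic order of the parts reversed. Fix an outcome in which both conclusions hold.

The faces of type $1$ have total weight $1$. By (E1), the edges through any one vertex have total weight at most $1/d$, so the faces of type $1$ that meet $\sigma_0$ have total weight at most $(r-1)/d<1/2$. Hence some face $\sigma$ of type $1$ is disjoint from $\sigma_0$ and is reached in both applications. Reading the second path backwards, we obtain forward paths $\sigma_0P\sigma$ and $\sigma P'\sigma_0$, where $P$ lies in $B$ and $P'$ lies in $B'$, and both faces are listed in the order $V_2,\dots,V_r$. The cyclic sequence $\sigma_0P\sigma P'$ has distinct vertices, and $P$ and $P'$ are non-empty. Any $r$ consecutive vertices in it are consecutive in one of the two paths, so it is the required tight cycle.
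\end{proof}

It remains to deduce the main theorem. To control the length of the cycle, we add a small extra part, an idea borrowed from Janzer's construction \cite{J}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\HH$ be an $r$-graph with $n$ vertices and at least $Kn^{r-1}\log n$ edges. Put
\[
 L=(r+1)\log n,\qquad d=\lceil K_0(r+1)\,L\rceil,\qquad M=4(r+1)^4d,
\]
where $K_0(r+1)$ is the constant for uniformity $r+1$. Then $M\lesssim\log n$.

A random partition of the vertices shows that $\HH$ has an $r$-partite subgraph with at least $(r!/r^r)|\HH|$ edges. As long as some face of this subgraph lies in fewer than $M$ edges, delete those edges. At most $Mn^{r-1}$ edges are deleted in total. So, if $K$ is large, we are left with a non-empty $r$-partite $r$-graph $\HH'$ in which every face lies in at least $M$ edges. In particular, $M\le n$.

Let $V_{r+1}$ be a set of $M$ new vertices, and let $\HH''=\{e\cup\{v\}:e\in\HH',\ v\in V_{r+1}\}$. This is an $(r+1)$-partite $(r+1)$-graph with at most $n^{r+1}=2^L$ edges, and each of its faces lies in at least $M$ edges. By Lemma~\ref{lem:existence} and Theorem~\ref{thm:cycle}, it contains a tight cycle of length $(r+1)k$, for some $k\ge2$, that visits the parts in cyclic order. The cycle has $k$ vertices in $V_{r+1}$, so $k\le M$.

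Delete these $k$ vertices from the cycle. Any $r$ consecutive vertices of the remaining sequence, together with one deleted vertex, were consecutive in the original cycle, so they form an edge of $\HH'$. We have found a tight cycle in $\HH$ of length $rk\le rM$, which is at most $K\log n$ if $K$ is large.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} and Janzer's construction show that, for every $r\ge3$,
\[
 \Omega\Bigl(n^{r-1}\frac{\log n}{\log\log n}\Bigr)\le\excr\le O\bigl(n^{r-1}\log n\bigr).
\]
We expect the lower bound to be the truth, but have not been able to prove this.

\begin{qn}
Is $\excr=O(n^{r-1}\log n/\log\log n)$ for every $r\ge3$?
\end{qn}

Our expanders keep a constant fraction of the original face degree $d$, and in return their small sets are only guaranteed to grow by a constant factor in time $1/d$. To gain a further factor of $\log d$ by this method, one would need growth by a power of $d$. This seems to require giving up a power of $d$ in the degrees, after which a path may use up all the vertices available at a face.

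The question is also related to cycles of bounded length. If the face degree needed to force a tight cycle could be lowered to $O(\log n/\log\log n)$ in uniformity $r+1$, then the last step of our proof would give, at the same density, tight cycles of length $O(\log n/\log\log n)$ in uniformity $r$. Such a Moore-type bound is close in spirit to a question of Conlon (see \cite{MPS}). He asked whether, for fixed $\ell>r$ divisible by $r$, an $r$-graph with no tight cycle of length $\ell$ has $O(n^{r-1+c/\ell})$ edges, where $c=c(r)$. Fang \cite{F} recently proved this with $(c\log\ell)/\ell$ in place of $c/\ell$.

\end{document}
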